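\documentclass[10pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\tM}{\widetilde M}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

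\begin{document}

\title{Quantum ergodic restriction without an asymmetry assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the traces of Laplace eigenfunctions on an arbitrary smooth hypersurface of a closed Anosov surface or of a closed hyperbolic manifold. The hypersurface is not assumed to be microlocally asymmetric. Along a subsequence of density one the traces equidistribute, except on the part of the hypersurface which is fixed by a reflection of a finite cover. On that part the limit is corrected by an explicit Hecke term. This gives a necessary and sufficient condition for quantum ergodic restriction. Moreover we prove that, on any closed manifold with ergodic geodesic flow, a hypersurface on which a positive proportion of the eigenfunctions tend to zero is totally geodesic.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

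We consider on a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq 2$ an orthonormal basis $(e_j)$ of eigenfunctions:
\[
Pe_j=\lambda_je_j,\qquad P=\sqrt{-\Delta},\qquad \lambda_1\leq\lambda_2\leq\dots
\]
Let $\phi^t$ be the geodesic flow on $X=S^*M$ and $m$ the normalized Liouville measure. When the flow is ergodic, almost all the eigenfunctions equidistribute in $X$ (see \cite{Shn74,Zel87,CdV85}). The quantum ergodic restriction problem is to decide for which hypersurfaces $H$ the traces $e_j|_H$ equidistribute as well. Some hypersurfaces have to be excluded, since the eigenfunctions which are odd under a reflection of $M$ vanish on its fixed set.

The first results concern boundary values and Cauchy data (see \cite{GL93,HZ04,CTZ13}). For the trace alone on an interior hypersurface, the reference result is due to J.~Toth and S.~Zelditch \cite{TZ13}. S.~Dyatlov and M.~Zworski gave a semiclassical version in \cite{DZ13}. Let $X_H$ be the set of unit covectors based on $H$, and let $R:X_H\to X_H$ be the reflection which reverses the normal component. These authors prove equidistribution under the \emph{asymmetry assumption} that
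\begin{equation}\label{asym}
\big\{\rho\in X_H:\exists t\neq0,\ \phi^t\rho\in X_H\text{ and }\phi^tR\rho=R\phi^t\rho\big\}\text{ has measure zero.}
\end{equation}
This involves all the returns of geodesics to $H$. It is checked in \cite{TZ13} for geodesic circles, closed horocycles and generic closed geodesics of hyperbolic surfaces. To our knowledge it has remained open, even on a hyperbolic surface, which curves carry equidistributed traces and what happens on the others. In the arithmetic setting, M.~Young \cite{You18} has shown that the Eisenstein series of the modular surface equidistribute on generic vertical geodesics but not on rational ones.

A closely related question, raised by J.~Bourgain and Z.~Rudnick in their work on flat tori \cite{BR11,BR12}, is to describe the hypersurfaces on which a sequence of eigenfunctions can vanish. For sequences of positive density, Toth and Zelditch give a partial answer in \cite{TZ21}, again under \eqref{asym}. We also mention the lower bounds of L.~El-Hajj and J.~Toth \cite{ET15} on strictly convex analytic curves in planar domains.

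Our purpose is to remove assumption \eqref{asym}. We solve the restriction problem, and the positive density case of the second question, for all Anosov surfaces and all closed hyperbolic manifolds.

Our setting resembles that of J.~Royer \cite{Roy10}, who extends the work of J.-F.~Bony \cite{Bon09} on the Helmholtz equation to a source concentrated on a submanifold, with absorption and trapping. The solution is written as the time integral of a damped propagator. Finite times give a sum of Lagrangian distributions carried by the flow-out of the source. The absorption makes large times uniformly small, so that the high frequency limit can be taken before the large time limit. Royer assumes that the flow-out returns on itself only along a set of measure zero, so these distributions do not interfere. We write the usual time average in this damped form on $M\times M$, with a source concentrated on the diagonal of $H\times H$. For the reflected part of the flow-out, the non-return assumption is then exactly \eqref{asym}. We keep the interferences, let the absorption go to zero, and show that only those produced by an isometry survive.\\

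Let us now fix the setting. The hypersurface $H$ is smooth and embedded, but not necessarily closed. Its Riemannian measure is $ds$, and $\abs K$ is the measure of $K\subset H$. On $X_H$ we use the measure $d\omega=ds(x)\,d\xi/\vol(S^*M)$, where $d\xi$ is the Euclidean measure of $S^*_xM$. The letters $A,B$ stand for classical pseudodifferential operators of order $0$ on $M$, with principal symbols $a,b$. For $w\in L^1(H)$ and for a sequence $(c_j)$ we set:
\[
Q_j(w,A,B)=\int_Hw\,Ae_j\,\overline{Be_j}\,ds,\qquad
\Mc(c_j)=\limsup_{N\to\infty}\frac1N\sum_{j\leq N}\abs{c_j}.
\]
If $\Mc(c_j)=0$ then $c_j\to0$ along a subsequence of density one. We say that the basis $(e_j)$ is \emph{quantum ergodic on $H$} if for all $w,A,B$:
\[
\Mc\Big(Q_j(w,A,B)-\int_{X_H}w\,a\bar b\,d\omega\Big)=0.
\]
We may take for $A$ a differential operator of order $k$ composed with $(1+P)^{-k}$. Thus this property determines the semiclassical measures of the Dirichlet traces and of the Neumann traces separately.

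Our geometrical assumption is the following:
\begin{equation}\label{hyp}
\begin{gathered}
(M,g)\text{ is a surface with Anosov geodesic flow,}\\
\text{or a manifold of constant curvature }-1.
\end{gathered}
\end{equation}
It holds for every negatively curved surface. We write $M=\G\backslash\tM$, where $\tM$ is the universal cover. A \emph{hidden reflection} is an isometric involution $\sigma$ of $\tM$ whose fixed set is a hypersurface, and such that $\G_\sigma=\G\cap\sigma\G\sigma$ has finite index in $\G$. It acts on the finite cover $M_\sigma=\G_\sigma\backslash\tM$. The image $F$ of its fixed set in $M$ is called a \emph{mirror}. The mirrors form an at most countable family of compact immersed totally geodesic hypersurfaces. To each of them we attach the Hecke operator:
\[
T_Fu=\frac1{[\G:\G_\sigma]}\sum_{\gamma\in\G_\sigma\backslash\G}u\circ\sigma\circ\gamma .
\]
It is selfadjoint on $L^2(M)$, has norm $1$ and commutes with $P$. We put $\theta_j(F)=\innp{T_Fe_j}{e_j}\in[-1,1]$.\\

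The main result is the following.

\begin{theorem}\label{th-main}
Assume \eqref{hyp}. For every hypersurface $H$, every orthonormal eigenbasis and all $w,A,B$ we have:
\begin{equation}\label{formula}
Q_j(w,A,B)=\int_{X_H}w\,a\bar b\,d\omega+\sum_F\theta_j(F)\int_{X_H}\one_F\,w\,a\,\overline{b\circ R}\,d\omega+r_j,
\end{equation}
where the sum is over all mirrors and $\Mc(r_j)=0$. In particular:
\[
\int_Hw\abs{e_j}^2ds=\frac1{\vol M}\Big(\int_Hw\,ds+\sum_F\theta_j(F)\int_{H\cap F}w\,ds\Big)+r_j .
\]
\end{theorem}

\begin{corollary}\label{cor-qer}
Assume \eqref{hyp}. Every orthonormal eigenbasis is quantum ergodic on $H$ if and only if $\abs{H\cap F}=0$ for every mirror $F$.
\end{corollary}

On a surface, the traces therefore equidistribute on every curve whose curvature is almost everywhere non-zero, and on every segment of a non-closed geodesic. For closed geodesics of hyperbolic surfaces the answer depends on arithmeticity. If $\G$ is not arithmetic, its commensurator is a lattice by a theorem of Margulis, so there are only finitely many mirrors. If $\G$ is arithmetic and $\gamma$ is the square of a hyperbolic element, then $\gamma-\gamma^{-1}$ belongs to the associated quaternion algebra. Hence it commensurates $\G$ (see \cite{MR03}), and it acts as the reflection in the axis of $\gamma$. So \emph{every} closed geodesic of an arithmetic surface is an exception.

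We say that $H$ is \emph{almost nodal} if, for some orthonormal eigenbasis, $e_j|_H\to0$ in $L^2_{\rm loc}(H)$ along a set $\Sc\subset\N$ of positive upper density.

\begin{theorem}\label{th-nodal}
Let $H$ be a connected hypersurface.
\begin{enumerate}
\item[(i)] Let $(M,g)$ be any closed manifold with ergodic geodesic flow. If $H$ is almost nodal, then it is totally geodesic.
\item[(ii)] Assume \eqref{hyp}. Then $H$ is almost nodal if and only if it lies in the mirror of a hidden reflection $\sigma$ with the following property: the group $\G^*$ generated by $\G$ and $\sigma$ contains $\G$ with finite index, and has a character equal to $1$ on $\G$ and to $-1$ at $\sigma$.
\end{enumerate}
\end{theorem}

In other words, under \eqref{hyp} the only examples are given by odd eigenfunctions of an orbifold covered by $M$. Note that these theorems say nothing about subsequences of density zero, and that for variable curvature in dimension $n\geq3$ we only prove theorem \ref{th-nodal}(i).\\

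To prove theorem \ref{th-main} we write $Q_j=\innp{Ge_j}{e_j}$. As in \cite{TZ13}, the operator $G$ splits into a pseudodifferential part and a Fourier integral part which quantizes $R$. We set $U(t)=e^{-itP}$, $G_t=U(t)GU(-t)$ and, for $\e>0$ and $T\geq0$:
\begin{equation}\label{def-u}
u_\e=\int_0^{+\infty}e^{-\e t}G_t\,dt,\qquad u_\e^T=\int_0^Te^{-\e t}G_t\,dt.
\end{equation}
In terms of kernels, $u_\e$ is the solution of the dissipative equation $(P_x-P_y-i\e)u_\e=-iG$ on $M\times M$, and $Q_j=\e\innp{u_\e e_j}{e_j}$. The absorption plays the role of the time average in the usual proofs of quantum ergodicity. We first take the high frequency limit for $u^T_\e$, then let $T\to+\infty$, and finally let $\e\to0$. What remains is carried by the invariant subsets of finite measure of the flow-out.

The main new step is to prove that such a subset comes from an isometry between finite covers of $M$. This is a rigidity statement for a measurable self-joining of the geodesic flow. It is in the spirit of the results of M.~Ratner \cite{Rat83} and of J.~Feldman and D.~Ornstein \cite{FO87} on horocycle flows.

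In section 2 we collect what we need about spectral averages and mirrors. In section 3 we describe the source term near $H$, and in section 4 we estimate the contribution of finite times. In section 5 we control large times and prove the results stated above. The rigidity statement is used there, and its proof is given in section 6.

\section{Preliminary results}

\subsection{Averages over the spectrum}

Let $N(\lambda)$ be the number of $\lambda_j\leq\lambda$. The local Weyl law (see \cite{Hor68,Sog14}) states that, uniformly in $x\in M$:
\begin{equation}\label{weyl}
\frac1{N(\lambda)}\sum_{\lambda_j\leq\lambda}Ae_j(x)\overline{Be_j(x)}\longrightarrow\frac1{\vol(S^*M)}\int_{S_x^*M}a\bar b\,d\xi .
\end{equation}
Moreover $N(\lambda)^{-1}\sum_{\lambda_j\leq\lambda}e_j(x)\overline{e_j(y)}$ is bounded, and tends to $0$ for $x\neq y$. From \eqref{weyl} and the Cauchy--Schwarz inequality we get:
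\begin{equation}\label{cont}
\Mc\big(Q_j(w,A,B)\big)\leq C\int_H\abs{w(x)}\nr{a}_{L^2(S^*_xM)}\nr{b}_{L^2(S^*_xM)}\,ds(x).
\end{equation}

\begin{lemma}\label{lem-isom}
Let $g_1,\dots,g_N$ be isometries of $\tM$ such that the cosets $\G g_k$ are distinct, let $\epsilon_k=\pm1$, and let $\Omega$ be a bounded fundamental domain for $\G$. Then:
\[
\frac1{N(\lambda)}\sum_{\lambda_j\leq\lambda}\Big\Vert\frac1N\sum_{k=1}^N\epsilon_k\,e_j\circ g_k\Big\Vert^2_{L^2(\Omega)}\longrightarrow\frac1N .
\]
\end{lemma}

\begin{proof}
The fixed set of a non-trivial isometry has measure zero. So for almost every $x$ the points $g_kx$ have distinct images in $M$. We expand the square and apply the Weyl law with dominated convergence.
\end{proof}

We fix $f\in C_0^\infty(]0,+\infty[,[0,1])$ equal to $1$ on $[1,2]$. For bounded operators on $L^2(M)$ and $h\in]0,1]$ we set:
\[
\innp{G}{G'}_h=h^n\Tr\big(G'^*Gf(hP)^2\big),\qquad\nr G_h^2=\innp GG_h .
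\]
We have $\nr G_h\leq C\nr G$. By the Weyl law there is $C_f>0$ such that, for a pseudodifferential operator $A$:
\begin{equation}\label{trace-pdo}
\innp A1_h\xrightarrow[h\to0]{}C_f\int_Xa\,dm .
\end{equation}
Two orthonormal sequences $(v_j)$, $(v_j')$ are said to be \emph{paired} if $v_j$ and $v'_j$ are eigenfunctions of $P$ for the same eigenvalue, and if this eigenvalue is comparable to $j^{1/n}$ for large $j$. The Cauchy--Schwarz inequality on each dyadic interval of the spectrum then gives:
\begin{equation}\label{mean-hs}
\Mc\big(\innp{Gv_j}{v_j'}\big)\leq C\limsup_{h\to0}\nr G_h .
\end{equation}

All the Fourier integral operators we use have order $0$ and are associated with local canonical graphs. Such operators are bounded on $L^2$, are stable under composition and adjunction, and have microlocal inverses where they are elliptic (see \cite[\S25.3]{Hor85}).

\begin{lemma}\label{lem-fix}
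Let $G$ be such an operator on $M$, and let $Z_0$ be the set of $\rho\in X$ such that $(\rho,\rho)\in WF'(G)$. Then, with $C$ depending only on $M$ and $f$:
\[
\limsup_{h\to0}\abs{\innp G1_h}\leq C\nr G\,m(Z_0)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $A$ be microlocally equal to the identity near $Z_0$, with $0\leq a\leq1$. By \eqref{trace-pdo}:
\[
\limsup_{h\to0}\abs{\innp{GA}1_h}\leq C\nr G\nr a_{L^2(X)} .
\]
The wave front relation of $G(1-A)$ does not meet the diagonal. Using a microlocal partition of unity we write this operator, modulo a smoothing one, as a finite sum of terms $B_1G'B_2$, where $G'$ is bounded and $B_1,B_2$ have disjoint microsupports. Since $f(hP)^2$ is a semiclassical pseudodifferential operator microsupported away from the zero section:
\[
\Tr\big(B_1G'B_2f(hP)^2\big)=\Tr\big(G'B_2f(hP)^2B_1\big)=O(h^\infty).
\]
We conclude by letting $\supp a$ shrink to the compact set $Z_0$.
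\end{proof}

\subsection{Geodesics and mirrors}\label{sec-mirrors}

In this paragraph we assume \eqref{hyp}. The geodesic flow of every finite cover of $M$ is mixing. Two points of $\tM$ are joined by a unique geodesic, two complete geodesics which stay at bounded distance have the same image, and every non-trivial free homotopy class contains a unique closed geodesic (see \cite{Ebe73,Kli74}).

Let $\sigma$ be an isometry of $\tM$ which fixes a point $x$ and acts on $T_x\tM$ as the reflection in a hyperplane. Then $\sigma$ is an involution, and its fixed set is the image of this hyperplane by $\exp_x$. If $\sigma$ is a hidden reflection, this set covers a component of the fixed set of $\sigma$ in $M_\sigma$, so the mirror is compact.

A reflection is determined by one tangent plane of its fixed set. It follows that a mirror determines $\sigma$ up to conjugacy by $\G$, and hence determines $T_F$. It also follows that two distinct local sheets of mirrors can only meet transversally.

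An isometry which commutes with a subgroup of finite index of $\G$ moves points by a bounded distance. So it preserves every geodesic and is trivial. Thus $\sigma$ is determined by the automorphism it induces on $\G_\sigma$, and there are at most countably many mirrors. We denote their union by $\Fc$.

Finally, let $\iota:L^2(M)\to L^2(M_\sigma)$ be the lift divided by $[\G:\G_\sigma]^{1/2}$. It is an isometry and $T_F=\iota^*\sigma^*\iota$, so:
\begin{equation}\label{theta}
\theta_j(F)=\innp{\iota e_j}{(\iota e_j)\circ\sigma}_{L^2(M_\sigma)} .
\end{equation}

\section{Around $H$}\label{sec-around}

In this section and the next one $(M,g)$ is any closed manifold. We work in a chart of Fermi coordinates $(x',x_n)$, and we fix a relatively compact open piece $H_0\subset\{x_n=0\}$ of $H$. We say that $A$ \emph{has sign $\pm$} if its microsupport in $X$ is a compact subset of $\{\pm\xi_n>0\}$ over this chart.

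Let $A$ and $B$ each have a sign, and choose $c_0>0$ such that $\abs{\xi_n}>c_0$ on both microsupports. Let $\Sigma$ be the set of unit covectors over $H_0$ such that $\abs{\xi_n}>c_0$ and $\xi_n$ has the sign of $A$. We fix $t_0>0$ so small that a geodesic issued from $\Sigma\cup R\Sigma$ does not meet $H_0$ for $0<\abs t\leq2t_0$. Then the formula
\[
\kappa(\phi^t\rho)=\phi^tR\rho,\qquad\rho\in\Sigma,\quad\abs t<t_0,
\]
defines a diffeomorphism between two open subsets of $X$. It preserves the contact form $\alpha=\xi\,dx$, since the restriction of $\alpha$ to $X_H$ is $\xi'dx'$. We extend it by homogeneity.

Let $\chi\in C_0^\infty(]-t_0,t_0[)$ have integral $1$, and let $w\in C_0^\infty(H_0)$. We define:
\[
\Ec_Av=\big(AU(t)v\big)\big|_{]-t_0,t_0[\times H_0},\qquad G=\Ec_B^*\,\chi(t)w(x)\,\Ec_A .
\]
The following proposition is a local form of the decomposition used in \cite{TZ13}.

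\begin{proposition}\label{prop-source}
We have $\nr G\leq C\nr w_\infty$, where $C$ does not depend on $w$. If $v,v'$ are eigenfunctions for the same eigenvalue, then:
\begin{equation}\label{matrix}
\innp{Gv}{v'}=\int_Hw\,Av\,\overline{Bv'}\,ds .
\end{equation}
Furthermore:
\begin{enumerate}
\item[(i)] If $A$ and $B$ have the same sign, $G$ is a pseudodifferential operator of order $0$. Its principal symbol $q$ satisfies $\int_Xq\,dm=\int_{X_H}w\,a\bar b\,d\omega$.
\item[(ii)] If they have opposite signs, $G$ is a Fourier integral operator associated with $\kappa$. It is microsupported in the cone over the compact set:
\[
Z=\big\{(\phi^{-t}\rho,\phi^{-t}R\rho):t\in\supp\chi,\ \rho\in WF(A)\cap X\text{ based on }\supp w\big\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We restrict to $x_n=0$ the small time parametrix of $AU(t)$. This represents $\Ec_A$ as an oscillatory integral with an amplitude of order $0$, between two manifolds of dimension $n$. Its canonical relation sends $\phi^{-t}(x',0,\xi)$ to $(t,x',-\abs\xi,\xi')$. This is a canonical graph, because $(\xi',\xi_n)\mapsto(\xi',\abs\xi)$ is a diffeomorphism from each half-space $\pm\xi_n>0$ onto its image. In particular $\Ec_A$ and $\Ec_B$ are bounded, which gives the estimate on $\nr G$.

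Two covectors with the same $(\xi',\abs\xi)$ are either equal or exchanged by $R$. So the composition theorem gives the nature of $G$ in both cases. Identity \eqref{matrix} follows from $\int\chi=1$. To compute the integral of $q$, we average \eqref{matrix} over $v=v'=e_j$ and apply the Weyl law on each side.
\end{proof}

\section{Contribution of finite times}

Let $\Phi^t=\phi^t\times\phi^t$. The flow-out of the reflected part of the source is:
\[
\Lambda=\big\{\Phi^t(\rho,R\rho):t\in\R,\ \rho\in\Sigma\big\}\subset X\times X .
\]
It is the union of the graphs of the maps $\kappa_t=\phi^t\kappa\phi^{-t}$ for $t\in\Q$. These graphs may overlap on sets of positive measure. For $Y\subset\Lambda$ we set:
\[
Y_\rho=\{y\in X:(\rho,y)\in Y\},\qquad\nu(Y)=\int_X\#Y_\rho\,dm(\rho).
\]
This defines a $\sigma$-finite measure on $\Lambda$, invariant under $\Phi^t$.

\begin{proposition}\label{prop-finite}
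Let $\e>0$ and $T\geq0$, and let $u_\e^T$ be given by \eqref{def-u}.
\begin{enumerate}
\item[(i)] If $A$ and $B$ have the same sign and $q_0=\int q\,dm$, then:
\[
\lim_{h\to0}\nr{\e u_\e^T-(1-e^{-\e T})q_0}_h^2=C_f\Big\Vert\e\int_0^Te^{-\e t}(q\circ\phi^{-t}-q_0)\,dt\Big\Vert^2_{L^2(m)} .
\]
\item[(ii)] If they have opposite signs and $\abs w\leq1$, then:
\[
\limsup_{h\to0}\nr{\e u_\e^T}_h^2\leq C\Big\Vert\e\int_0^Te^{-\e t}\one_{\Phi^tZ}\,dt\Big\Vert_{L^2(\nu)},
\]
where $C$ does not depend on $w$, $\e$ or $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) This is the Egorov theorem on $[0,T]$, followed by \eqref{trace-pdo}.

(ii) The operator $G_t$ is microsupported on $\Phi^tZ$. If $(\rho,\rho)\in WF'(G_s^*G_t)$, there is therefore $y$ such that $(\rho,y)\in\Phi^tZ\cap\Phi^sZ$. Lemma \ref{lem-fix} gives:
\[
\limsup_{h\to0}\abs{\innp{G_t}{G_s}_h}\leq C\,\nu(\Phi^tZ\cap\Phi^sZ)^{\frac12}.
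\]
These scalar products are uniformly bounded. We integrate them on $[0,T]^2$ against $\e^2e^{-\e(t+s)}dt\,ds$, whose mass is at most $1$. The result follows from the Fatou lemma and the Cauchy--Schwarz inequality.
\end{proof}

\section{Convergence of the traces}

\subsection{Control of large times}

The next proposition replaces assumption \eqref{asym}. It is proved in section \ref{sec-rigid}.

\begin{proposition}\label{prop-rigid}
Assume \eqref{hyp}. Let $Y\subset\Lambda$ be a measurable set, invariant under $\Phi^t$, such that $\nu(Y)<\infty$. Then almost every $\rho\in\Sigma$ such that $(\rho,R\rho)\in Y$ is based on $\Fc$.
\end{proposition}

With this in hand we can remove first the time cut-off and then the absorption.

\begin{proposition}\label{prop-large}
Let $w,A,B$ be as in section \ref{sec-around}.
\begin{enumerate}
\item[(i)] If the flow is ergodic and $A,B$ have the same sign, then for all paired sequences:
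\[
\Mc\Big(\int_Hw\,Av_j\,\overline{Bv'_j}\,ds-\innp{v_j}{v'_j}\int_{X_H}w\,a\bar b\,d\omega\Big)=0 .
\]
\item[(ii)] If \eqref{hyp} holds, $A,B$ have opposite signs and $\abs w\leq1$, then:
\[
\Mc\big(Q_j(w,A,B)\big)\leq C\abs{\supp w\cap\Fc}^{\frac14},
\]
where $C$ does not depend on $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent{\bf 1.} For paired sequences we have $\innp{Gv_j}{v_j'}=\innp{\e u_\e v_j}{v'_j}$. Thanks to the absorption we also have, uniformly in $h$:
\[
\nr{\e u_\e-\e u_\e^T}_h\leq Ce^{-\e T}.
\]
So proposition \ref{prop-finite} remains true for $T=+\infty$. Statement (i) now follows from \eqref{mean-hs}, by letting $\e\to0$ and using the mean ergodic theorem.\\

\noindent{\bf 2.} We apply the mean ergodic theorem to the unitary group defined by $\Phi^t$ on $L^2(\nu)$. As $\e\to0$, the function $\e\int_0^\infty e^{-\e t}\one_{\Phi^tZ}\,dt$ converges to the orthogonal projection $p\geq0$ of $\one_Z$ on invariant functions. Hence:
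\[
\Mc(Q_j)\leq C\nr p_{L^2(\nu)}^{\frac12}.
\]
We choose a strictly invariant representative of $p$. The sets $\{p>1/k\}$ are invariant and have finite measure, so proposition \ref{prop-rigid} applies to each of them. This gives $\nu(Z\cap\{p>0\})\leq C\abs{\supp w\cap\Fc}$. Since:
\[
\nr p^2=\innp p{\one_Z}\leq\nr p\,\nu(Z\cap\{p>0\})^{\frac12},
\]
we obtain (ii).
\end{proof}

\subsection{Computation of the limit}

\begin{proof}[Proof of theorem \ref{th-main}]
\noindent{\bf 1. Reductions.} The sets $H\cap F$ are disjoint up to sets of measure zero, and $\abs{\theta_j(F)}\leq1$. So the explicit terms in \eqref{formula} satisfy estimate \eqref{cont}, and so does $r_j$. By density in $L^1(H)$ we may assume that $w=\one_K$, where $K$ is a small compact set, either disjoint from $\Fc$ or contained in one local sheet of a mirror $F$.

In the second case, $H$ and this sheet are tangent at almost every point of $K$ and induce the same measure on $K$. We may thus replace $H$ by the sheet, and then assume that $w$ is smooth.

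In both cases we can approximate $a$ and $b$ in $L^2(S^*_xM)$, uniformly for $x$ near $K$, by symbols which vanish near $\xi_n=0$. By \eqref{cont} and linearity, we may assume that $A$ and $B$ each have a sign. If the signs are equal, then $a\,\overline{b\circ R}=0$, and the result follows from proposition \ref{prop-large}(i) after smoothing $w$. From now on the signs are opposite, so $a\bar b=0$.\\

\noindent{\bf 2. Away from the mirrors.} Assume that $K\cap\Fc=\emptyset$. Let $w_k\in C_0^\infty(H_0,[0,1])$ be equal to $1$ on $K$, with supports shrinking to $K$. Then $w_k\to\one_K$ in $L^1(H)$ and $\abs{\supp w_k\cap\Fc}\to0$. Proposition \ref{prop-large}(ii) and \eqref{cont} give $\Mc(Q_j(\one_K,A,B))=0$, as required.\\

\noindent{\bf 3. On a mirror.} We lift the chart to $M_\sigma$ in such a way that $H_0$ is fixed by $\sigma$. Up to smoothing operators, whose contribution is negligible, the kernels of $A$ and $B$ are supported in the chart, and we lift them too. We set:
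\[
v_j=\iota e_j,\qquad v_j'=v_j\circ\sigma,\qquad B'=\sigma^*B\sigma^*.
\]
These sequences are paired on $M_\sigma$. The operator $B'$ has the same sign as $A$, and its symbol over $H_0$ is $b\circ R$. Since $B'v_j'=(Bv_j)\circ\sigma=Bv_j$ on $H_0$, we have:
\[
Q_j(w,A,B)=[\G:\G_\sigma]\int_{H_0}w\,Av_j\,\overline{B'v_j'}\,ds .
\]
We apply proposition \ref{prop-large}(i) on $M_\sigma$, whose volume is $[\G:\G_\sigma]\vol M$. Together with \eqref{theta}, this gives the term $\theta_j(F)\int w\,a\,\overline{b\circ R}\,d\omega$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor-qer}]
The condition is sufficient by \eqref{formula}. Conversely, assume that $H\cap F$ contains a compact set $K$ of positive measure. We choose an eigenbasis which also diagonalizes $T_F$. By lemma \ref{lem-isom}, the average of $\theta_j(F)^2=\nr{T_Fe_j}^2$ tends to $[\G:\G_\sigma]^{-1}$. So $\Mc(\theta_j(F))>0$, and equidistribution fails for $A=B=1$ and $w=\one_K$. By \eqref{cont} it also fails for some smooth $w$.
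\end{proof}

\subsection{Characterization of almost nodal hypersurfaces}

\begin{proof}[Proof of theorem \ref{th-nodal}(i)]
\noindent{\bf 1. A reflection law.} Let $\Sc$ be the set of indices given by the definition. For $\rho,\rho'\in X$ we write $\rho\rightsquigarrow\rho'$ if there are a Fourier integral operator $G$, whose canonical transformation sends $\rho$ to $\rho'$, and an operator $A$ elliptic at $\rho'$, such that:
\[
\nr{A(e_j-Ge_j)}_{L^2(M)}\to0\quad\text{along }\Sc .
\]
This relation is transitive, by composition. It is also preserved by $\Phi^t$, since conjugating $A$ and $G$ by $U(t)$ does not change this norm.

Let $\rho\in X_H$ be transversal to $H$. We claim that $\rho\rightsquigarrow R\rho$. Take $A$ and $B$ with opposite signs, microlocally equal to the identity near $\rho$ and $R\rho$ respectively. At $t=0$ these two covectors have the same image $\zeta$ in $T^*(\R\times H)$, and no other covector has this image. Microlocally near $\zeta$, the trace of $U(t)e_j$ on $\R\times H$ is therefore equal to $\Ec_Ae_j+\Ec_Be_j$, up to a smoothing operator applied to $e_j$. This trace tends to $0$ in $L^2_{\rm loc}$ along $\Sc$. The claim follows if we apply a microlocal inverse of $\Ec_B$.\\

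\noindent{\bf 2. Successive reflections.} Assume that the second fundamental form of $H$ does not vanish on some unit tangent vector. We orient the Fermi coordinates so that, near this vector, geodesics satisfy $-c_2\leq\ddot x_n\leq-c_1<0$. A geodesic which leaves $H$ there with $\dot x_n=\eta>0$ comes back after a time $O(\eta)$, with a non-zero normal velocity of size $O(\eta)$.

Let $N\geq1$. For $\eta$ small enough we obtain a broken geodesic which is reflected transversally on $H$ at small times $t_0<t_1<\dots<t_{N+1}$. We write its piece on $[t_k,t_{k+1}]$ as $t\mapsto\phi^t\rho_k$. Along this geodesic $x_n$ is strictly concave for small times, and is positive exactly on $]t_k,t_{k+1}[$. Hence $\rho_0,\dots,\rho_N$ are distinct. Since $\phi^{t_k}\rho_{k-1}=R\phi^{t_k}\rho_k$, the first step gives $\rho_k\rightsquigarrow\rho_0$ for $1\leq k\leq N$.\\

\noindent{\bf 3. Conclusion.} Let $A$ be elliptic at $\rho_0$, with a small enough microsupport. We have found Fourier integral operators $G^{(1)},\dots,G^{(N)}$, whose initial microsupports are disjoint, such that $G^{(k)}e_j=Ae_j+o(1)$ along $\Sc$. Let $\mu=\int\abs a^2dm>0$. By quantum ergodicity, after removing from $\Sc$ a set of density zero, $\nr{Ae_j}^2$ tends to $\mu$ and $\Vert G^{(k)}e_j\Vert^2$ tends to the integral of the symbol of $G^{(k)*}G^{(k)}$. This integral is thus equal to $\mu$.

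By \eqref{trace-pdo} and lemma \ref{lem-fix}, $\langle G^{(k)},G^{(l)}\rangle_h$ tends to $C_f\mu$ if $k=l$ and to $0$ otherwise. Therefore:
\[
\mu\limsup_{h\to0}h^n\sum_{j\in\Sc}f(h\lambda_j)^2\leq\lim_{h\to0}\Big\Vert\frac1N\sum_{k=1}^NG^{(k)}\Big\Vert_h^2=\frac{C_f\,\mu}N .
\]
We divide by $\mu$ and let $N\to\infty$. This shows that $\Sc$ has density zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{th-nodal}(ii)]
Assume that $H$ is almost nodal. By corollary \ref{cor-qer} it meets some mirror $F$ in a set of positive measure, so it is tangent to $F$ at some point. As $H$ is connected and totally geodesic, $H\subset F$. By theorem \ref{th-main}, $\theta_j(F)\to-1$ along $\Sc$, once a set of density zero is removed. According to \eqref{theta} this means that $e_j\circ\sigma+e_j\to0$ in $L^2_{\rm loc}(\tM)$.

By induction on the length of words, for every $\gamma\in\G^*$ there is a sign $\epsilon(\gamma)$ such that $e_j\circ\gamma-\epsilon(\gamma)e_j\to0$ in $L^2_{\rm loc}(\tM)$ along $\Sc$. This sign is unique, so $\epsilon$ is the required character. If $\G\backslash\G^*$ has at least $N$ elements, lemma \ref{lem-isom} shows that the upper density of $\Sc$ is at most $1/N$. So the index is finite.

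Conversely, let $g_1,\dots,g_N$ represent $\G\backslash\G^*$ and let $\epsilon$ be the character. The operator $u\mapsto\frac1N\sum\epsilon(g_k)\,u\circ g_k$ is the orthogonal projection on the functions which transform according to $\epsilon$. It commutes with $P$. By lemma \ref{lem-isom}, in an adapted eigenbasis its range contains a subsequence of density $1/N$. These eigenfunctions are odd under $\sigma$, so they vanish on $F$.
\end{proof}

\section{Invariant sets of finite measure in the flow-out}\label{sec-rigid}

In this section we assume \eqref{hyp} and prove proposition \ref{prop-rigid}. We have $\ker\alpha=E^u\oplus E^s$, and $d\alpha$ puts these two bundles in duality. The strong unstable and stable foliations $W^u$ and $W^s$ have smooth leaves and are of class $C^1$ (see \cite{HK90}), so the Fubini theorem applies along their leaves.

The restriction of $d\phi^t$ to $E^u_\rho$ is conformal, and we denote its ratio by $J_t(\rho)$. We use the bounded distortion property in the following form. For every $C_0$ there is $C_1$ such that, for $t\geq0$ and $\rho\in X$:
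\begin{equation}\label{distortion}
\phi^t\text{ is }C_1J_t(\rho)\text{-Lipschitz on the ball }B\big(\rho,C_0/J_t(\rho)\big).
\end{equation}

We also need the affine structure of the leaves (see \cite[\S3.1]{KK07}). There are diffeomorphisms $\Theta^u_\rho:E^u_\rho\to W^u(\rho)$, which depend continuously on $\rho$ in the local $C^2$ topology, such that:
\[
\Theta^u_\rho(0)=\rho,\qquad d\Theta^u_\rho(0)={\rm Id},\qquad\phi^t\circ\Theta^u_\rho=\Theta^u_{\phi^t\rho}\circ d\phi^t ,
\]
and such that $(\Theta^u_{\rho'})^{-1}\circ\Theta^u_\rho$ is affine for $\rho'\in W^u(\rho)$. In constant curvature this is the Euclidean structure of horospheres. The same statements hold for stable leaves, with time reversed.

We may assume that $\nu(Y)>0$. By ergodicity, $\#Y_\rho$ is almost everywhere equal to an integer $D\geq1$. The set $Y$ is only measurable, and our task is to show that it is a finite cover of $X$. We begin with its regularity along the leaves.

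\begin{lemma}\label{lem-leaves}
There is a set $X_0\subset X$ of full measure with the following property. For every $z=(\rho,y)\in Y$ with $\rho\in X_0$ there are affine isomorphisms $\psi^u_z:W^u(\rho)\to W^u(y)$ and $\psi^s_z:W^s(\rho)\to W^s(y)$, sending $\rho$ to $y$, such that:
\begin{enumerate}
\item[(i)] Their differentials at $\rho$ preserve the duality between $E^u$ and $E^s$.
\item[(ii)] If $\rho'\in W^u(\rho)\cap X_0$, then $y\mapsto y'=\psi^u_{(\rho,y)}(\rho')$ is a bijection from $Y_\rho$ to $Y_{\rho'}$, and $\psi^u_{(\rho',y')}=\psi^u_{(\rho,y)}$. The same holds for stable leaves.
\end{enumerate}
Moreover, for $\rho\in X_0$ the $D$ points of $Y_\rho$ lie on distinct stable leaves.
\end{lemma}

\begin{proof}
\noindent{\bf 1.} Two smooth maps have the same differential at almost every point where they coincide. So for almost every $\rho$ and all $z=(\rho,y)\in Y$, the maps $\kappa_t$, $t\in\Q$, which send $\rho$ to $y$ have a common differential $\ell_z$. It preserves $\ker\alpha$ and $d\alpha$, and we have:
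\begin{equation}\label{equiv}
\ell_{\Phi^kz}\circ d\phi^k=d\phi^k\circ\ell_z,\qquad k\in\mathbb Z.
\end{equation}

Up to a set of measure zero, $X$ is a countable union of sets on each of which $Y_\rho$ is given by a fixed list of $D$ maps $\kappa_t$. By inner regularity we find a compact set $K$ with $m(K)>1/2$ which is a finite disjoint union of compact subsets of such sets. Thus at two close enough points of $K$, the fibers of $Y$ are given by the same $D$ maps. These maps are uniformly $C^2$ on balls of a fixed radius. Moreover, over $K$ the maps $\ell_z^{\pm1}$ are bounded and the points of $Y_\rho$ are uniformly separated.

Let $X_0$ be a $\phi^1$-invariant set of full measure on which $\#Y_\rho=D$, the $\ell_z$ are defined, and both half-orbits under $\phi^1$ visit $K$ with frequency $m(K)$. For $\rho\in X_0$, two distinct points of $Y_\rho$ are separated at each visit. This proves the last statement of the lemma.

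If $v\in E^u_\rho$, then by \eqref{equiv} the vector $d\phi^{-k}\ell_zv$ tends to $0$ along the visits to $K$. So $\ell_zE^u_\rho=E^u_y$, and similarly $\ell_zE^s_\rho=E^s_y$. We set:
\[
\psi^u_z=\Theta^u_y\circ\ell_z\circ(\Theta^u_\rho)^{-1},
\]
and we define $\psi^s_z$ in the same way. Property (i) is then clear, and $\psi^u_{\Phi^kz}\circ\phi^k=\phi^k\circ\psi^u_z$.\\

\noindent{\bf 2.} Let $\rho'\in W^u(\rho)\cap X_0$. We write $z_k=(\rho_k,y_k)=\Phi^{-k}z$ and $\rho_k'=\phi^{-k}\rho'$. Since $m(K)>1/2$, there are infinitely many $k\geq0$ such that $\rho_k$ and $\rho_k'$ both belong to $K$. We only consider these $k$, and the constants below may depend on $z$ and $\rho'$.

Let $J=J_k(\rho_k)$. The distance from $\rho_k$ to $\rho'_k$ along the leaf is $O(J^{-1})$, and $J_k(y_k)$ is comparable to $J$ by \eqref{equiv}. Let $\tilde\kappa$ be the map of the list which sends $\rho_k$ to $y_k$. On $W^u(\rho_k)$, the maps $\tilde\kappa$ and $\psi^u_{z_k}$ have the same value and the same differential at $\rho_k$. Hence:
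\[
d\big(\tilde\kappa(\rho_k'),\psi^u_{z_k}(\rho'_k)\big)=O(J^{-2}).
\]
Both points are at distance $O(J^{-1})$ from $y_k$, so \eqref{distortion} yields:
\[
d\big(\phi^k\tilde\kappa(\rho'_k),\psi^u_z(\rho')\big)=O(J^{-1})\xrightarrow[k\to\infty]{}0 .
\]
For large $k$ the point $\phi^k\tilde\kappa(\rho'_k)$ belongs to the finite set $Y_{\rho'}$. It is therefore eventually equal to $y'=\psi^u_z(\rho')$. As $\tilde\kappa$ runs through the list, we see that $y\mapsto y'$ is a bijection.

Finally, let $z'=(\rho',y')$. The endomorphism $d\psi_z^u(\rho')^{-1}\ell_{z'}$ of $E^u_{\rho'}$ is conjugate, by the conformal map $d\phi^k$, to $d\psi^u_{z_k}(\rho_k')^{-1}d\tilde\kappa(\rho'_k)$. The latter tends to the identity, so the former is the identity. The affine maps $\psi^u_{z'}$ and $\psi^u_z$ then have the same value and differential at $\rho'$, so they are equal. The stable case is obtained by reversing time.
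\end{proof}

We call \emph{local symmetry} a local homeomorphism from an open subset of $X$ to $X$ which commutes with the flow for short times, and which maps stable and unstable plaques affinely into leaves of the same foliation.

\begin{lemma}\label{lem-unique}
Two local symmetries on a connected open set which coincide on a set of positive measure are equal.
\end{lemma}

\begin{proof}
Consider a small product box in which they coincide on a set of positive measure. Two affine maps which agree on a set of positive measure are equal. So by the Fubini theorem and the commutation with the flow, the two maps agree on a family of positive measure of whole weak unstable plaques. These plaques cut every stable plaque crossing the box in a set of positive measure. Hence the maps agree on these stable plaques, and then on the box. The interior of the coincidence set is thus non-empty, and the same argument shows that it is closed.
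\end{proof}

\begin{proposition}\label{prop-cover}
There are a covering $\pi:\widehat X\to X$ of degree $D$ and a finite covering map $\Psi:\widehat X\to X$, which intertwines the lifted flow with $\phi^t$, such that $Y_\rho=\Psi(\pi^{-1}(\rho))$ for almost every $\rho$.
\end{proposition}

\begin{proof}
\noindent{\bf 1.} Let $\rho\in X_0$ be such that almost every $\rho'\in W^s(\rho)$ belongs to $X_0$ and has almost all of $W^u(\rho')$ in $X_0$. Almost every $\rho$ has this property. For a small $r>0$ which does not depend on $\rho$, we consider the open box:
\[
\Bc=\big\{\phi^t\Theta^u_{\rho'}(v):\rho'\in W^s_r(\rho),\ v\in E^u_{\rho'},\ \abs v<r,\ \abs t<r\big\},
\]
where $W^s_r(\rho)$ is the ball of radius $r$ in the leaf. These boxes cover $X$.

Let $z=(\rho,y)\in Y$. For \emph{every} $\rho'\in W^s_r(\rho)$ we put $y'=\psi^s_z(\rho')$, and we denote by $\ell':E^u_{\rho'}\to E^u_{y'}$ the inverse transpose of $d\psi^s_z(\rho')$. We define on $\Bc$:
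\[
\Psi_z\big(\phi^t\Theta^u_{\rho'}(v)\big)=\phi^t\Theta^u_{y'}(\ell'v).
\]
The map $(y',v,t)\mapsto\phi^t\Theta^u_{y'}(v)$, with $y'\in W^s(y)$, is a local homeomorphism. This follows from transversality for small $v$, and the general case reduces to this one by applying the flow for a large negative time. So $\Psi_z$ is a local homeomorphism. It commutes with the flow and is affine on unstable plaques.

We now apply lemma \ref{lem-leaves}, first along $W^s(\rho)$ and then along $W^u(\rho')$. By property (i), $\ell'$ is the differential of $\psi^u_{(\rho',y')}$ whenever $\rho'\in X_0$. It follows that for almost every $p\in\Bc$ the $D$ points $\Psi_z(p)$ are distinct and form the fiber $Y_p$.\\

\noindent{\bf 2.} We prove that $\Psi_z$ is also affine on stable plaques. For almost every connected stable plaque in $\Bc$, almost every point $p$ of the plaque belongs to $X_0$ and satisfies $\Psi_z(p)\in Y_p$. By lemma \ref{lem-leaves} there are affine maps $\psi_1,\dots,\psi_D$ on this plaque, with values in distinct stable leaves, such that $Y_p=\{\psi_1(p),\dots,\psi_D(p)\}$ at all these points.

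The finitely many closed sets $\{\Psi_z=\psi_i\}$ are disjoint, and their union is dense in the plaque. By connectedness, one of them is the whole plaque. By continuity $\Psi_z$ is then affine on every stable plaque, so it is a local symmetry.\\

\noindent{\bf 3.} Let $\widehat X$ be the space of germs of local symmetries whose value at almost every $p$ lies in $Y_p$, and let $\pi$ be the projection on the base point. By lemma \ref{lem-unique}, such a germ at a point of $\Bc$ is the germ of exactly one of the maps $\Psi_z$. So $\pi$ is a covering of degree $D$. The evaluation map $\Psi:\widehat X\to X$ is a local homeomorphism between compact manifolds, hence a finite covering. It has the required properties by construction.
\end{proof}

To go from the flow to the metric we use the following known result. For $n\geq3$ it is Mostow rigidity \cite{Mos68}. For $n=2$ it is marked length spectrum rigidity, combined with the fact that isomorphisms of surface groups are induced by diffeomorphisms. This rigidity is due to J.-P.~Otal and C.~Croke in negative curvature \cite{Ota90,Cro90}, and to C.~Guillarmou, T.~Lefeuvre and G.~Paternain for Anosov surfaces \cite{GLP25}.

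\begin{theorem}\label{th-mls}
Let $\G_1,\G_2$ be orientation-preserving subgroups of finite index in $\G$. Let $\vartheta:\G_1\to\G_2$ be an isomorphism such that the closed geodesics of $\gamma$ and $\vartheta(\gamma)$ have the same length for all $\gamma\neq1$. Then $\vartheta$ is the conjugation by an isometry of $\tM$.
\end{theorem}

\begin{proof}[Proof of proposition \ref{prop-rigid}]
\noindent{\bf 1.} We consider a connected component of $\widehat X$, still denoted by $\widehat X$. The maps $\pi$ and $\Psi$, followed by the projection on $M$, send $\pi_1(\widehat X)$ onto subgroups $\G_1$ and $\G_2$ of finite index in $\G$. Replacing $\widehat X$ by a finite cover, we may assume that both preserve the orientation.

These two homomorphisms have the same kernel. Indeed both are injective if $n\geq3$. If $n=2$, each kernel is the center of $\pi_1(\widehat X)$, because the class of the fiber is central and $\G_1,\G_2$ have trivial centers. So we get an isomorphism $\vartheta:\G_1\to\G_2$.

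Every non-trivial element of $\G_1$ has a power represented by a closed orbit in $\widehat X$, and $\Psi$ sends this orbit to a closed orbit with the same period. Hence $\vartheta$ preserves lengths. By theorem \ref{th-mls} it is induced by an isometry $\sigma$ of $\tM$. We denote by $\sigma_*$ its action on $S^*\tM$.\\

\noindent{\bf 2.} We lift $\pi$ and $\Psi$ to maps $\tilde\pi$ and $\tilde\Psi$ from the universal cover of $\widehat X$ to $S^*\tM$. The maps $\tilde\Psi$ and $\sigma_*\tilde\pi$ are equivariant for the same homomorphism, so they stay at bounded distance from each other. Both intertwine the flows. By paragraph \ref{sec-mirrors} they send each orbit to the same geodesic, that is:
\[
\tilde\Psi=\phi^\tau\sigma_*\tilde\pi ,
\]
where $\tau$ is a continuous flow-invariant function on $\widehat X$. The flow on $\widehat X$ is Anosov and preserves a volume, so it is ergodic and $\tau$ is constant.

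We do this for all the components, and we compose the isometries on both sides with elements of $\G$. This gives a countable set of pairs $(\sigma,\tau)$, where $\sigma$ commensurates $\G$, with the following property. For almost every $(\rho,y)\in Y$ and any lifts $\tilde\rho,\tilde y$, one of these pairs satisfies $\tilde y=\phi^\tau\sigma_*\tilde\rho$. This property is invariant under $\Phi^t$. So it holds at $(\rho,R\rho)$ for almost every $\rho\in\Sigma$ such that $(\rho,R\rho)\in Y$.\\

\noindent{\bf 3.} We lift $H_0$ to $\tM$ and we fix $x\in H_0$ whose image is not in $\Fc$. For each pair $(\sigma,\tau)$ we consider on $S^*_x\tM$ the equation:
\[
R\rho=\phi^\tau\sigma_*\rho .
\]
If $\tau\neq0$ it has at most one solution, since only one geodesic joins $\sigma x$ to $x$. If $\tau=0$ and there is a solution, then $\sigma x=x$ and the equation is linear. Its solutions then have measure zero unless $\sigma_*=R$ on $T^*_x\tM$. In that case $\sigma$ would be a hidden reflection fixing $x$, which is excluded.

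Thus the solutions have measure zero in $S^*_x\tM$ for each of the countably many pairs. The Fubini theorem completes the proof.
\end{proof}

\end{document}
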